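\documentclass[reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[lmargin=2.5cm,tmargin=2cm,bmargin=2cm,rmargin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Hardy's inequality and Littlewood's problem]{Hardy's inequality for arbitrary spectra and the sharp constant in Littlewood's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

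\begin{abstract}
We prove a sharp form of Hardy's inequality, for $0<p\le 1$, in which the weight of a frequency depends only on its rank in the spectrum. For $p=1$ this shows that the best constant in the inequality of McGehee, Pigno and Smith is $\pi$. We then show that a sum of $N$ distinct exponentials has $L^1$ norm at least $\frac{4}{\pi^2}\log N-C$. This is the strong Littlewood conjecture up to an additive constant.
\end{abstract}

\maketitle

\section{Introduction}

The inequality of Hardy and Littlewood \cite{HL27} says that a function $f=\sum_{k\ge1}a_kz^{k-1}$ in the Hardy space $H^p$ of the disc, $0<p\le1$, satisfies $\sum_k |a_k|^pk^{p-2}\le C_p\|f\|_p^p$. When $p=1$ the best constant is $\pi$. Nothing of the kind holds in $L^1$, and it is natural to ask how much cancellation is needed. For Goldberg's local Hardy spaces \cite{Goldberg}, Dafni, Lau, Picon and Vasconcelos \cite{DLPV}, extending work of Dafni and Liflyand \cite{DL}, proved
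\begin{equation}\label{eq:local}
\int_{\R^n}\frac{|\widehat f(\xi)|^p}{(1+|\xi|)^{n(2-p)}}\,d\xi\le C\|f\|_{h^p}^p,\qquad 0<p\le1,
\end{equation}
by means of molecules whose moments vanish only approximately.

Cancellation can also come from gaps in the spectrum. McGehee, Pigno and Smith \cite{MPS} discovered that, for $p=1$, the size of a frequency can be replaced by its rank: for all integers $\lambda_1<\dots<\lambda_N$,
\begin{equation}\label{eq:MPS}
\sum_{k=1}^N\frac{|a_k|}{k}\le C\int_0^1\Big|\sum_{k=1}^Na_ke^{2\pi i\lambda_kx}\Big|\,dx .
\end{equation}
Their motivation was Littlewood's problem \cite{HL48}. In its strong form, this asks whether arithmetic progressions minimize the integral in \eqref{eq:MPS} when all $a_k=1$. For a progression the integral is the Lebesgue constant
\[
L_N=\frac{4}{\pi^2}\log N+O(1),\qquad \frac4{\pi^2}=0.405\ldots
\]
(see \cite[Chapter II]{Zygmund}). A lower bound $c\log N$ follows from \eqref{eq:MPS}, and was obtained independently by Konyagin \cite{Konyagin}. Stegeman \cite{Stegeman} and Yabuta \cite{Yabuta} reached $c\approx0.129$. The best value known to us is $c\approx0.17$, due to Bloom and Green \cite{BG}. These constants come from test functions of the type introduced in \cite{MPS}. Being based on duality, that method does not apply when $p<1$.

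Our purpose here is to find the sharp constant in both problems. Theorem~\ref{thm:hardy} gives a rank version of Hardy's inequality which is sharp in the whole range $0<p\le1$, and in particular gives \eqref{eq:MPS} with $C=\pi$. On $\R^n$ it yields a companion to \eqref{eq:local}, with a constant independent of the dimension, in which $(1+|\xi|)^n$ is replaced by the measure of the part of the spectrum preceding $\xi$. Our main result, Theorem~\ref{thm:main}, implies that
\begin{equation}\label{eq:intro}
\int_0^1\Big|\sum_{k=1}^Ne^{2\pi i\lambda_kx}\Big|\,dx\ \ge\ \frac{4}{\pi^2}\log N-C
\end{equation}
for all distinct integers $\lambda_1,\dots,\lambda_N$, with $C$ absolute. It also shows that every minimizing set is a union of boundedly many progressions with the same difference. We do not remove the additive constant, so the exact comparison with $L_N$ is not settled here.

The key step is a lower bound for $\int\log(1+|f|^2/t^2)$ at each height $t$. We write this integral as a limit of normalized logarithms of determinants, expand each determinant as a sum of squares of minors, and count the triangular minors. Recovering a norm by integrating in $t$ is the idea behind Coulson's formula for the energy of a graph \cite{Coulson}. The count uses one end of the spectrum and gives \eqref{eq:intro} with $1/\pi$ in place of $4/\pi^2$. The two ends together give the missing factor $4/\pi$, provided they are far apart compared with their lengths. We show that this separation holds at all but boundedly many of the larger heights once the spectrum has many almost periods, and that at the heights where it has few, an even larger factor is gained. In this part we use damping by an outer function as in \cite{MPS}, the large additive energy of initial segments of the spectrum as in \cite{BG}, and the sampling argument of Croot and Sisask \cite{CS}.

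Section~\ref{sec:notation} fixes the notation and recalls what we need from additive combinatorics. Hardy's inequality is proved in Section~\ref{sec:hardy}, and Section~\ref{sec:littlewood} is devoted to Littlewood's problem.

\section{Notation and preliminaries}\label{sec:notation}

We write $\T=\R/\Z$ and $e_\lambda(x)=e^{2\pi i\lambda\cdot x}$ for $\lambda\in\Z^n$, $x\in\T^n$. The group $\Z^n$ is ordered lexicographically. On the torus, $\spec g$ is the set where $\widehat g\neq0$, and $\langle g,F\rangle=\int g\overline F$. We use $|E|$ for both Lebesgue measure and cardinality. The constants implied by $\lesssim$ and $O(\cdot)$ are absolute unless a subscript indicates otherwise.

For a trigonometric polynomial $f$ and $t>0$, set
\[
M_f(t):=\int_{\T^n}\log\Big(1+\frac{|f(x)|^2}{t^2}\Big)dx .
\]
This is a nonincreasing function of $t$. An integration by parts gives
\begin{equation}\label{eq:power}
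z^p=\frac{\sin(\pi p/2)}{\pi}\int_0^\infty p\,t^{p-1}\log\Big(1+\frac{z^2}{t^2}\Big)dt,\qquad z\ge0,\quad 0<p<2 .
\end{equation}

For a finite set $X\subset\Z$, we denote by $kX$ the sumset $X+\dots+X$ with $k$ terms. The additive energy of $W\subset\Z$ is $\|\sum_{\lambda\in W}e_\lambda\|_4^4$. The next lemma combines three standard results, for which we refer to \cite[Chapters 2 and 6]{TV}.

\begin{lemma}\label{lem:BSG}
If a finite nonempty set $W\subset\Z$ has additive energy at least $c|W|^3$, then there are $W_0\subset W$ and $d\lesssim_c1$ such that $X=W_0-W_0$ satisfies
\[
|W|\lesssim_c|W_0|\le|X|\lesssim_c|W|,\qquad |kX|\le k^d|X|\quad\text{for all }k\ge1 .
\]
\end{lemma}

\begin{proof}
The existence of $W_0$ with the first property is the Balog--Szemer\'edi--Gowers theorem. The Pl\"unnecke--Ruzsa inequality then gives $|2X+W_0|\lesssim_c|W_0|$. By Ruzsa's covering lemma, $2X\subset Y+X$ for a set $Y$ with $d:=|Y|\le|2X+W_0|/|W_0|$. Hence $kX\subset(k-1)Y+X$, and $|(k-1)Y|\le k^d$.
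\end{proof}

\section{Hardy's inequality for arbitrary spectra}\label{sec:hardy}

For $0<p<2$ and $k\ge1$, define in terms of the Beta function
\[
c_k(p):=\frac{\sin(\pi p/2)}{\pi}\,B\Big(k-1+\frac p2,\,2-p\Big).
\]
These weights decrease in $k$, and $k^{2-p}c_k(p)\to\Gamma(2-p)\sin(\pi p/2)/\pi$ as $k\to\infty$.

\begin{theorem}\label{thm:hardy}
Let $f=\sum_{k=1}^Na_ke_{\lambda_k}$, where $\lambda_1<\dots<\lambda_N$ are in $\Z^n$ and $a_k\in\C$. Then, for $0<p<2$,
\begin{equation}\label{eq:hardyp}
\sum_{k=1}^Nc_k(p)|a_k|^p\le\|f\|_p^p .
\end{equation}
In particular,
\[
\sum_{k=1}^N\frac{|a_k|}{k-\frac12}\le\pi\|f\|_1 .
\]
\end{theorem}

Some of the $a_k$ are allowed to vanish. The theorem follows from an estimate at a single height.

\begin{proposition}\label{prop:det}
Let $f$ be as in Theorem~\ref{thm:hardy} and, for $s>0$, set
\[
\tau(s):=\bigg(\frac{1}{1-e^{-s}}\sum_{k=1}^N|a_k|^2e^{-ks}\bigg)^{1/2}.
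\]
Then $M_f(t)\ge s$ whenever $0<t\le\tau(s)$.
\end{proposition}

\begin{proof}
Consider the matrix $A(x,y)=\widehat f(y-x)$, $x,y\in\Z^n$, and let $A_{I,J}$ be its submatrix with rows $I$ and columns $J$. For a finite set $X\subset\Z^n$ put
\[
Z(X):=\sum_{I\subset X}\ \sum_{\substack{J\subset\Z^n\\|J|=|I|}}t^{-2|I|}\,|\det A_{I,J}|^2 ,
\]
where the empty minor equals $1$. Let $x$ be the least element of $X$, and let
\[
X_k:=X\setminus\{x+\lambda_k-\lambda_j:\ 1\le j\le k\}.
\]
Note that $x\notin X_k$ and $|X_k|\ge|X|-k$. We claim that
\begin{equation}\label{eq:recursion}
Z(X)\ge Z(X\setminus\{x\})+t^{-2}\sum_{k=1}^N|a_k|^2Z(X_k).
\end{equation}

The pairs $(I,J)$ with $x\notin I$ contribute $Z(X\setminus\{x\})$. Now fix $k$ with $a_k\ne0$ and let $y=x+\lambda_k$. If $x'\in X$ and $A(x',y)\ne0$, then $x'=x+\lambda_k-\lambda_j$ for some $j$, and $j\le k$ because $x'\ge x$. So the column $y$ vanishes on $X_k$. Consequently, if $I'\subset X_k$ and $\det A_{I',J'}\neq0$, then $y\notin J'$, and the sets $I=I'\cup\{x\}$, $J=J'\cup\{y\}$ satisfy
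\[
|\det A_{I,J}|=|a_k|\,|\det A_{I',J'}| .
\]
The pair $(I,J)$ determines $(k,I',J')$. Indeed, $y$ is a column of $A_{I,J}$ which is supported in the row $x$, and an invertible matrix cannot have two such columns. This proves \eqref{eq:recursion}.

The hypothesis $t\le\tau(s)$ means that $e^{-s}+t^{-2}\sum_k|a_k|^2e^{-ks}\ge1$. Since $Z(\emptyset)=1$, induction on $|X|$ in \eqref{eq:recursion} gives
\begin{equation}\label{eq:growth}
Z(X)\ge e^{s|X|}.
\end{equation}

Multiplying $f$ by a character, we may assume that all $\lambda_k$ lie in $[0,D]^n$ for an integer $D$. For an integer $L>D$, let $\mathcal C$ be the matrix indexed by $\{0,\dots,L-1\}^n$ with entries $\mathcal C(x,y)=\sum_{\gamma\in\Z^n}\widehat f(y-x+L\gamma)$. It is diagonalized by the characters of $(\Z/L\Z)^n$, with eigenvalues $f(j/L)$. Take $X=\{0,\dots,L-D-1\}^n$. Since $X+\lambda_k\subset\{0,\dots,L-1\}^n$ for every $k$, each nonzero minor in $Z(X)$ is a minor of $\mathcal C$. By the Cauchy--Binet formula and \eqref{eq:growth},
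\[
\prod_{j\in(\Z/L\Z)^n}\Big(1+\frac{|f(j/L)|^2}{t^2}\Big)=\det(\mathrm{Id}+t^{-2}\mathcal C\mathcal C^*)=\sum_{|I|=|J|}t^{-2|I|}|\det\mathcal C_{I,J}|^2\ge e^{s(L-D)^n}.
\]
Take logarithms, divide by $L^n$ and let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hardy}]
By Proposition~\ref{prop:det}, the set $\{t:M_f(t)\ge s\}$ contains $(0,\tau(s)]$. So \eqref{eq:power} and Tonelli's theorem give
\begin{equation}\label{eq:mixed}
\|f\|_p^p=\frac{\sin(\pi p/2)}{\pi}\int_0^\infty p\,t^{p-1}M_f(t)\,dt\ge\frac{\sin(\pi p/2)}{\pi}\int_0^\infty\tau(s)^p\,ds .
\end{equation}
Put $a_k=0$ for $k>N$. The numbers $q_k=(1-e^{-s})e^{-(k-1)s}$, $k\ge1$, add up to $1$, and $\tau(s)^2=e^{-s}(1-e^{-s})^{-2}\sum_kq_k|a_k|^2$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\tau(s)^p\ge(1-e^{-s})^{1-p}\sum_k|a_k|^pe^{-(k-1+p/2)s}.
\end{equation}
Inserting this in \eqref{eq:mixed} yields \eqref{eq:hardyp}.
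\end{proof}

\begin{example}
For $0<p\le1$, the left-hand side of \eqref{eq:hardyp} cannot be multiplied by any constant larger than $1$. Consider $f=(1-\rho e_1)^{-1}$ on $\T$, a uniform limit of polynomials, and let $\rho\uparrow1$. If $p=1$, both sides are asymptotic to $\frac1\pi\log\frac1{1-\rho}$. The same example shows that $\pi$ is the best constant in \eqref{eq:MPS}. If $p<1$, both sides tend to
\[
\frac{\sin(\pi p/2)}{\pi}B\Big(\frac p2,1-p\Big)=\frac{\Gamma(1-p)}{\Gamma(1-p/2)^2}=\int_\T|1-e_1|^{-p}.
\]
\end{example}

Next we pass to $\R^n$. When $\widehat f$ is supported in a translate of a cone $\{|\xi|\le C\xi_1\}$, the quantity $\mu(\xi_1)$ below is at most a multiple of $(1+|\xi|)^n$, which gives the weight in \eqref{eq:local}. Thinner spectra give larger weights.

\begin{corollary}
Let $0<p\le1$ and $f\in L^1(\R^n)\cap L^p(\R^n)$. Suppose that $E_y:=\{\xi\in\supp\widehat f:\xi_1\le y\}$ is bounded for every $y\in\R$, and let $\mu(y)=|E_y|$. Then
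\[
\int_{\{\widehat f\ne0\}}\frac{|\widehat f(\xi)|^p}{\mu(\xi_1)^{2-p}}\,d\xi\le\frac{\pi}{\Gamma(2-p)\sin(\pi p/2)}\int_{\R^n}|f(x)|^p\,dx .
\]
\end{corollary}

\begin{proof}
The function $f_L(x)=L^n\sum_{\gamma\in\Z^n}f(L(x+\gamma))$ is in $L^1(\T^n)$, has Fourier coefficients $\widehat f(\lambda/L)$, and satisfies $\|f_L\|_p^p\le L^{np-n}\|f\|_p^p$. Each $\lambda\in\spec f_L$ has a finite rank $k(\lambda)$ in $\spec f_L$. Applying Theorem~\ref{thm:hardy} to the Fej\'er means of $f_L$ and passing to the limit, we get
\[
L^{-n}\sum_{\lambda\in\spec f_L}L^{n(2-p)}c_{k(\lambda)}(p)\,|\widehat f(\lambda/L)|^p\le\|f\|_p^p .
\]
If $\widehat f(\xi)\ne0$, then $\mu(\xi_1)>0$, and $\lambda=\lfloor L\xi\rfloor$ (coordinatewise) is in $\spec f_L$ for large $L$. Since $E_{\xi_1}$ is compact, $k(\lambda)\le|\Z^n\cap LE_{\xi_1}|\le(\mu(\xi_1)+o(1))L^n$. Write the sum as the integral of a step function in $\xi$. The result follows from Fatou's lemma and the monotonicity and asymptotics of $c_k(p)$.
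\end{proof}

\section{The sharp constant in Littlewood's problem}\label{sec:littlewood}

Throughout this section $\Lambda=\{\lambda_1<\dots<\lambda_N\}\subset\Z$ and $f=\sum_{\lambda\in\Lambda}e_\lambda$. We write $\lambda_k'=\lambda_{N+1-k}$ and
\[
\Delta(h):=|\Lambda\,\triangle\,(\Lambda+h)|,\qquad r(\Lambda):=\tfrac12\min_{h\ne0}\Delta(h).
\]
Thus $r(\Lambda)\ge1$ is the least number of arithmetic progressions, all with the same difference, into which $\Lambda$ can be partitioned.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every set $\Lambda$ of $N$ integers,
\[
\Big\|\sum_{\lambda\in\Lambda}e_\lambda\Big\|_1\ge\frac4{\pi^2}\log N+\frac1{60}\log r(\Lambda)-C .
\]
\end{theorem}

In particular, if $\|f\|_1\le L_N+u$, then $r(\Lambda)\lesssim e^{60u}$.

\subsection{Regular levels and test functions}

We distribute the norm of $f$ among the heights by setting
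\[
\nu(a,b):=\frac1\pi\int_a^bM_f(t)\,dt .
\]
By \eqref{eq:power}, $\nu(0,\infty)=\|f\|_1$.

\begin{definition}
A \emph{level} is one of the numbers $1,2,4,8,\dots$. A level $T$ is \emph{regular} if $TM_f(T)\le2\pi$, and \emph{irregular} otherwise.
\end{definition}

Irregular levels cause no difficulty, because the monotonicity of $M_f$ gives
\begin{equation}\label{eq:irregular}
\nu(T/2,T)>1\qquad\text{if $T$ is irregular.}
\end{equation}
If $T$ is regular, the definition of $M_f$ gives
\begin{equation}\label{eq:regular}
\int\min(|f|,T)^2\lesssim T,\qquad|\{|f|>T\}|\lesssim\frac1T,\qquad\int\log^+\frac{|f|}T\lesssim\frac1T .
\end{equation}
Let $\Omega=\Omega_T$ be the outer function with $|\Omega|=\min(1,T/|f|)$ and positive mean. Then $\spec\Omega\subset[0,\infty)$ and $\widehat\Omega(0)=\exp(-\int\log^+(|f|/T))$. Therefore, for regular $T$,
\begin{equation}\label{eq:outer}
\|1-\Omega\|_2^2\le2-2\widehat\Omega(0)\lesssim1/T .
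\end{equation}

\begin{lemma}\label{lem:local}
Let $t<T$ be regular levels, $\Omega=\Omega_T$ and $S=\{t<|f|\le T\}$.
\begin{itemize}
\item[(i)] $\int_S|f|\le\nu(t,T)+O(1)$.
\item[(ii)] If $|G|\lesssim|\Omega|$ and $\|G\|_2\lesssim t^{-1/2}$, then $\int_{\T\setminus S}|f||G|\lesssim1$.
\item[(iii)] Let $g$ be a trigonometric polynomial with $|\widehat g|\le1$ and $|g|\le2|f|$, having $O(T)$ frequencies in $(-\infty,y]$. If $|F|\le1$, $\|F\|_2\le t^{-1/2}$ and $\spec F\subset(-\infty,y]$, then
\[
\langle g,F\overline\Omega\rangle=\langle g,F\rangle+O(1),\qquad|\langle g,F\rangle|\le\int_S|g||F|+O(1).
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $z\ge0$ we have
\[
\int_0^t\log\Big(1+\frac{z^2}{\sigma^2}\Big)d\sigma\le t\log\Big(1+\frac{z^2}{t^2}\Big)+2t,\qquad\int_T^\infty\log\Big(1+\frac{z^2}{\sigma^2}\Big)d\sigma\le\frac{z^2}T .
\]
With $z=|f|$, both right-hand sides have integral $O(1)$ over $S$, by regularity and \eqref{eq:regular}. So (i) follows from \eqref{eq:power} with $p=1$.

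In (ii), the set $\{|f|\le t\}$ contributes at most $\|\min(|f|,t)\|_2\|G\|_2\lesssim1$, and $\{|f|>T\}$ contributes $O(T|\{|f|>T\}|)=O(1)$.

In (iii), the function $F(1-\overline\Omega)$ has spectrum in $(-\infty,y]$ and $L^2$ norm $O(T^{-1/2})$. Parseval's identity and the Cauchy--Schwarz inequality give the first assertion. The second follows by applying (ii) to $G=F\overline\Omega$.
\end{proof}

The test functions are supplied by a dual form of Proposition~\ref{prop:det}.

\begin{lemma}\label{lem:dual}
Let $t\ge1$, let $\kappa_1<\dots<\kappa_m$ be integers and let $\varepsilon_k=\pm1$. There is a function $F$ on $\T$ with $|F|\le1$, $\|F\|_2\le t^{-1/2}$, $\spec F\subset(-\infty,\kappa_m]$ and real coefficients $\widehat F(\kappa_k)$ such that
\[
\sum_{k=1}^m\varepsilon_k\widehat F(\kappa_k)\ge\frac1\pi\log\frac mt-O(1).
\]
\end{lemma}

\begin{proof}
Let
\[
w_k=\int_0^{1/t}e^{-(k-1/2)s}\,ds=\frac{1-e^{-(k-1/2)/t}}{k-1/2},\qquad\Psi(z)=\int_t^\infty\log\Big(1+\frac{z^2}{\sigma^2}\Big)d\sigma .
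\]
Then $\sum_{k\le m}w_k\ge\log(m/t)-O(1)$. Moreover $\Psi(z)\le z^2/t$, and $\Psi'(z)=2\arctan(z/t)\in[0,\pi]$ for $z\ge0$.

Let $\mathcal V$ be the space of trigonometric polynomials with spectrum in $\{\kappa_1,\dots,\kappa_m\}\cup(\kappa_m,\infty)$. For $g\in\mathcal V$, Proposition~\ref{prop:det} and \eqref{eq:jensen} with $p=1$, applied to $g$, give
\[
\int\Psi(|g|)=\int_t^\infty M_g(\sigma)\,d\sigma\ge\int_0^{1/t}(\tau(s)-t)\,ds\ge\sum_{k\le m}w_k|\widehat g(\kappa_k)|-1 .
\]
If $g=g_1+g_2$ with $g_1\in L^1$ and $g_2\in L^2$, then $\Psi(|g|)\le\pi|g_1|+|g_2|^2/t$. Applying these two inequalities to $g/\theta$ and optimizing in $\theta>0$, we obtain
\[
\sum_{k\le m}w_k|\widehat g(\kappa_k)|\le\pi\|g_1\|_1+\inf_{\theta>0}\Big(\frac{\|g_2\|_2^2}{\theta t}+\theta\Big)\le\pi\big(\|g_1\|_1+t^{-1/2}\|g_2\|_2\big).
\]
Thus the functional $g\mapsto\frac1\pi\sum_k\varepsilon_kw_k\widehat g(\kappa_k)$ on $\mathcal V$ has norm at most $1$ with respect to $\inf(\|g_1\|_1+t^{-1/2}\|g_2\|_2)$. By the Hahn--Banach theorem it equals $\langle g,F\rangle$ for some $F$ with $|F|\le1$ and $\|F\|_2\le t^{-1/2}$. Testing on characters shows that $\widehat F(\kappa_k)=\varepsilon_kw_k/\pi$ and that $\widehat F$ vanishes on $(\kappa_m,\infty)$.
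\end{proof}

\subsection{The two ends of the spectrum}

The factor $4/\pi$ comes from the following estimate.

\begin{proposition}\label{prop:two}
Let $t<T\le N/4$ be regular levels, and suppose that
\begin{equation}\label{eq:separated}
\max(\lambda_T-\lambda_t,\ \lambda_t'-\lambda_T')\le\ell:=\lambda_T'-\lambda_T .
\end{equation}
Then $\nu(t,T)\ge\frac4{\pi^2}\log(T/t)-O(1)$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:dual} to $\lambda_1,\dots,\lambda_T$ and multiply the resulting function by $\overline\Omega$. Do the same for the set $-\Lambda$ and take the complex conjugate. By Lemma~\ref{lem:local}(iii), we get functions $U$ and $V$, bounded pointwise by $|\Omega|$ and in $L^2$ by $t^{-1/2}$, such that
\[
\spec U\subset(-\infty,\lambda_T],\qquad\spec V\subset[\lambda_T',\infty),\qquad\operatorname{Re}\langle f,U+V\rangle\ge\frac2\pi\log\frac Tt-O(1).
\]
After multiplication by a constant close to $1$, we may assume that $\|U\|_\infty,\|V\|_\infty<1$.

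Let
\[
\Theta(\zeta)=\frac2\pi\sum_{j\ge0}\frac{(-1)^j\zeta^j}{2j+1},\qquad|\zeta|<1 .
\]
The function $e^{i\theta/2}$, $|\theta|<\pi$, has Fourier coefficients $2(-1)^j/(\pi(1-2j))$, $j\in\Z$. Hence its Poisson integral on the disc is $\varphi(\zeta)=\zeta\Theta(\zeta)+\Theta(\overline\zeta)$. For $|w|=1$ and $z=we^{i\theta}$ we have $(z+w)/|z+w|=we^{i\theta/2}$, so the Poisson integral of $(z+w)/|z+w|$ on the bidisc is
\[
\Phi(z,w)=z\,\Theta(z\overline w)+w\,\Theta(w\overline z).
\]
In particular $|\varphi|\le1$ and $|\Phi|\le1$. Using the series near the origin, we also get $|\varphi(\zeta)-\varphi(0)|\lesssim|\zeta|$ and $|\Phi(z,w)|\lesssim|z|+|w|$.

Put $\zeta=U\overline V$, so that $\spec\zeta\subset(-\infty,-\ell]$, and put $R=\Theta(\zeta)-\Theta(0)$. Then $\varphi(\zeta)-\varphi(0)=\zeta\Theta(\zeta)+\overline R$. The first term has only negative frequencies and the second only positive ones, so
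\[
\|R\|_2\le\|\varphi(\zeta)-\varphi(0)\|_2\lesssim\|\zeta\|_2\le t^{-1/2}.
\]
Now
\[
\Phi(U,V)=\frac2\pi(U+V)+UR+V\overline R .
\]
By \eqref{eq:separated}, $\spec(UR)\subset(-\infty,\lambda_t]$ and $\spec(V\overline R)\subset[\lambda_t',\infty)$. Each of these half-lines contains $t$ points of $\Lambda$, so the last two terms contribute $O(1)$ to $\langle f,\Phi(U,V)\rangle$. By Lemma~\ref{lem:local}(i) and (ii),
\[
\frac4{\pi^2}\log\frac Tt-O(1)\le\operatorname{Re}\langle f,\Phi(U,V)\rangle\le\int_S|f|+O(1)\le\nu(t,T)+O(1).\qedhere
\]
\end{proof}

Condition \eqref{eq:separated} can fail at many levels, for instance when the density of $\Lambda$ increases rapidly towards its median. We show next that this does not happen if $\Lambda$ has many almost periods.

\begin{proposition}\label{prop:upper}
Let $\delta>0$ and let $T_0\ge2/\delta$ be a level. Suppose that $\Delta(h)<T_0$ for at least $\delta T_0$ integers $h$. Then
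\[
\nu(T_0,\infty)\ge\frac4{\pi^2}\log\frac N{T_0}-O_\delta(1).
\]
\end{proposition}

\begin{proof}
We may assume that $N\ge4T_0$. Let $B$ be a finite set of such integers with $|B|\ge\delta T_0$, and let $H=\max_{h\in B}|h|\ge1$. The function $y\mapsto|\Lambda\cap[y,y+H)|$ on $\Z$ has finite support and total variation $\Delta(H)<T_0$, so it is bounded by $T_0$. For $T\le N/4$, the interval $[\lambda_T,\lambda_T']$ contains at least $N/2$ points of $\Lambda$. Therefore
\begin{equation}\label{eq:middle}
\lambda_T'-\lambda_T\ge H\Big(\frac N{2T_0}-1\Big)\ge\frac{HN}{4T_0}.
\end{equation}

Let $\rho(y)=|\Lambda\cap[y-H,y+2H)|$, which has total variation at most $3T_0$. There are at most $T_0|B|$ pairs $(\lambda,h)\in\Lambda\times B$ with $\lambda+h\notin\Lambda$. Hence $\rho(\lambda)\ge|B|/2$ for all but at most $2T_0$ points $\lambda\in\Lambda$. Call an interval of integers \emph{dense} if it is a maximal interval on which $\rho>|B|/4$ and it contains a point where $\rho\ge|B|/2$. Each dense interval accounts for at least $|B|/4$ of the variation of $\rho$, so there are at most $12/\delta$ of them.

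Let $\sigma$ be a level with $4T_0\le\sigma\le N/4$. Each of the intervals $[\lambda_\sigma,\lambda_{2\sigma}]$ and $[\lambda_{2\sigma}',\lambda_\sigma']$ has $\sigma+1>2T_0$ points of $\Lambda$, and so it meets a dense interval. Call $\sigma$ \emph{exceptional} if one of these two intervals contains an endpoint of a dense interval. There are $O_\delta(1)$ exceptional levels. For any other $\sigma$, each of the two intervals lies inside a dense interval. Packing them with disjoint windows of length $3H$, each containing more than $|B|/4$ points of $\Lambda$, we find
\begin{equation}\label{eq:ends}
\max(\lambda_{2\sigma}-\lambda_\sigma,\ \lambda_\sigma'-\lambda_{2\sigma}')\le3H\Big(1+\frac{4(\sigma+1)}{|B|}\Big)\lesssim_\delta\frac{H\sigma}{T_0}.
\end{equation}
Summing \eqref{eq:ends} over $\sigma$ and comparing with \eqref{eq:middle}, we obtain a constant $C_\delta\ge4$ with the following property: \eqref{eq:separated} holds whenever $4T_0\le t<T\le N/C_\delta$ and $[t,T)$ contains no exceptional level.

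Apart from $O_\delta(1)$ intervals of the form $[\sigma,2\sigma]$, the range $[T_0,N]$ is thus covered by $O_\delta(1)$ non-overlapping intervals $[a,b]\subset[T_0,N/4]$, with levels as endpoints, such that \eqref{eq:separated} holds for any two levels $t<T$ in $[a,b]$. In each of them, apply Proposition~\ref{prop:two} between the smallest and the largest regular level, if there are at least two, and apply \eqref{eq:irregular} to the remaining levels. Since $1>\frac4{\pi^2}\log2$, this gives $\nu(a,b)\ge\frac4{\pi^2}\log(b/a)-O(1)$. Adding these estimates completes the proof.
\end{proof}

\subsection{Levels with few almost periods}

At the remaining levels we gain the factor $7/5$, which exceeds $4/\pi$. The idea is to isolate a structured part of the left end of $\Lambda$. It produces mass on a set where $1-e_h$ is small for many $h$. If $\Delta(h)$ is large for one of these $h$, then Hardy's inequality for $(1-e_h)f$ produces additional mass elsewhere.

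\begin{proposition}\label{prop:dichotomy}
There are absolute constants $C_1,C_2\ge1$ with the following property. For every $K\ge2$ there is $\delta(K)>0$ such that, if $t<T\le N/C_1$ are regular levels with $T/t\le K$, then at least one of the following holds:
\begin{itemize}
\item[(a)] $\displaystyle\nu(t,T)\ge\frac7{5\pi}\log\frac Tt-C_2$;
\item[(b)] $\Delta(h)<T$ for at least $\delta(K)T$ integers $h$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\Omega$ and $S$ be as in Lemma~\ref{lem:local}.

\smallskip
\noindent\textbf{Step 1: additive energy.} Let $m=C_1T$, with $C_1$ an integer to be chosen, and put $W=\{\lambda_1,\dots,\lambda_m\}$ and $P=\sum_{\lambda\in W}e_\lambda$. Since $|f\Omega|=\min(|f|,T)$ and $\spec(P(1-\overline\Omega))\subset(-\infty,\lambda_m]$,
\[
m=\langle f,P\overline\Omega\rangle+\langle f,P(1-\overline\Omega)\rangle\le\|\min(|f|,T)\|_2\,m^{1/2}+m^{1/2}\|P\|_4\|1-\Omega\|_4 .
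\]
By \eqref{eq:regular}, the first term on the right is at most $m/2$ if $C_1$ is a large enough absolute constant, which we now fix. By \eqref{eq:outer}, $\|1-\Omega\|_4^4\le4\|1-\Omega\|_2^2\lesssim1/T$. Hence $\|P\|_4^4\gtrsim m^3$. Lemma~\ref{lem:BSG} gives $W_0\subset W$ and $X=W_0-W_0$, both of size comparable to $T$, with $|kX|\le k^d|X|$ and $d\lesssim1$. Note that $X=-X$ and $0\in X$.

\smallskip
\noindent\textbf{Step 2: isolating the structured part.} For each $k\ge1$ there is a positive multiple $k'$ of $k$, bounded in terms of $k$, with
\[
|(k'+k)X|\le\tfrac65|k'X| .
\]
Otherwise $|jkX|$ would grow like $(6/5)^j$ for long enough to exceed $(jk)^d|X|$. Define $k_1=1$ and $k_{i+1}=k_i+2k_i'$, fix $w_0\in W_0$, and let $Q_i=w_0+k_iX$. These sets increase and contain $W_0$. By the pigeonhole principle there is $i\le m/t\le C_1K$ with
\begin{equation}\label{eq:gap}
|W\cap(Q_{i+1}\setminus Q_i)|\le t .
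\end{equation}
Write $Q=Q_{i+1}$. Since $k_{i+1}\lesssim_K1$, we have $|X|\le|Q|\le|Q+X|\lesssim_K|X|$. The function
\[
\psi=\frac{1}{|k_i'X|}\,\mathbf 1_{w_0+(k_i+k_i')X}*\mathbf 1_{k_i'X}
\]
takes values in $[0,1]$, equals $1$ on $Q_i$ and vanishes outside $Q$. By the Cauchy--Schwarz inequality and Parseval's identity, $\|\sum_\lambda\psi(\lambda)e_\lambda\|_1\le(6/5)^{1/2}<10/9$.

Let $F$ be given by Lemma~\ref{lem:dual} for the set $W\cap Q_i$, with all signs positive, and define $G$ by $\widehat G=\frac9{10}\psi\widehat F$. Then
\[
|G|\le1,\qquad\|G\|_2\le t^{-1/2},\qquad\spec G\subset Q\cap(-\infty,\lambda_m].
\]
The points counted in \eqref{eq:gap} contribute at most $t^{1/2}\|G\|_2\le1$ to $|\langle f,G\rangle|$, while $|W\cap Q_i|\ge|W_0|\gtrsim T$. So Lemmas~\ref{lem:dual} and \ref{lem:local}(iii) give
\begin{equation}\label{eq:on}
\int_S|f||G|\ge\frac9{10\pi}\log\frac Tt-O(1),
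\end{equation}
where the error is independent of $K$.

\smallskip
\noindent\textbf{Step 3: almost periods of $G^2$.} Let $\epsilon=K^{-2}$. We claim that there is $B\subset\Z$ with $|B|\gtrsim_KT$ and
\begin{equation}\label{eq:periods}
\|G^2(1-e_h)\|_2\le\epsilon\,t^{-1/2}\qquad\text{for all }h\in B .
\end{equation}
Choose $\xi_1,\dots,\xi_q$ independently and uniformly in $Q$, and let $v_j=|Q|\widehat G(\xi_j)$. Then $\mathbb E\,v_je_{\xi_j}=G$ and $\mathbb E|v_j|^2\le|Q|/t\lesssim_K1$. Therefore
\[
\mathbb E\,\Big\|G^2-\frac Gq\sum_{j=1}^qv_je_{\xi_j}\Big\|_2^2\le\frac{|Q|}{qt}\|G\|_2^2\lesssim_K\frac1{qt}.
\]
Fix $q\lesssim_K1$ large enough. By Markov's inequality, with probability at least $1/2$ this norm is at most $\frac\epsilon4t^{-1/2}$ and all $v_j$ are $O_K(1)$. Rounding each $v_j$, with error at most $\epsilon/4$, to one of $O_K(1)$ values changes the norm by at most $\frac\epsilon4t^{-1/2}$. Hence there are fixed numbers $u_1,\dots,u_q$ and a set $\mathcal L\subset Q^q$ with $|\mathcal L|\gtrsim_K|Q|^q$ such that
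\[
\Big\|G^2-\frac Gq\sum_{j=1}^qu_je_{\xi_j}\Big\|_2\le\frac\epsilon2t^{-1/2}\qquad\text{for all }\xi\in\mathcal L .
\]
The map $(\xi,x)\mapsto(\xi_1+x,\dots,\xi_q+x)$ sends $\mathcal L\times X$ into $(Q+X)^q$. So some point $\eta$ has at least $|\mathcal L||X|/|Q+X|^q\gtrsim_KT$ preimages, and these have distinct values of $x$. For each such $x$, the function $G^2e_x$ is within $\frac\epsilon2t^{-1/2}$ of $\frac Gq\sum_ju_je_{\eta_j}$ in $L^2$. Fixing one of them, say $x_0$, we obtain \eqref{eq:periods} for the set $B$ of differences $x-x_0$.

\smallskip
\noindent\textbf{Step 4: the alternative.} If $\Delta(h)<T$ for all $h\in B$, then (b) holds. Suppose instead that $\Delta(h)\ge T$ for some $h\in B$. The polynomial $g=(1-e_h)f$ has $\Delta(h)$ nonzero coefficients, all equal to $\pm1$. Apply Lemma~\ref{lem:dual} to its first $T$ frequencies, with the signs of these coefficients, and then Lemma~\ref{lem:local}(iii). With $\omega=|1-e_h|/2$, this gives
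\begin{equation}\label{eq:off}
\int_S|f|\,\omega\ge\frac1{2\pi}\log\frac Tt-O(1).
\end{equation}
Since $0\le\omega\le1$, \eqref{eq:periods} implies $\|G\omega\|_4^4\le\|G^2\omega\|_2^2\le\epsilon^2/t$. By H\"older's inequality and \eqref{eq:regular} at the level $t$,
\begin{equation}\label{eq:overlap}
\int_S|f||G|\,\omega\le T|S|^{3/4}\|G\omega\|_4\lesssim\frac Tt\,\epsilon^{1/2}\le1 .
\end{equation}
Finally, $1\ge|G|+\omega-|G|\omega$. Multiplying by $|f|$, integrating over $S$ and using \eqref{eq:on}, \eqref{eq:off} and \eqref{eq:overlap}, we get $\int_S|f|\ge\frac7{5\pi}\log(T/t)-O(1)$. Lemma~\ref{lem:local}(i) now gives (a).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\beta=\frac4{3\pi}$, and note that $\beta<\frac7{5\pi}$ and $\beta-\frac4{\pi^2}>\frac1{60}$. Fix a level $K\ge2$ such that
\[
\frac7{5\pi}\log u-C_2\ge\beta\log u\qquad\text{for all }u\ge K .
\]
Let $\delta=\delta(K^2)$ be given by Proposition~\ref{prop:dichotomy}, and fix a level $T_*\ge\max(K^2,2/\delta)$. All of these are absolute constants.

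Let $T_0$ be the least level $T\ge T_*$ such that $\Delta(h)<T$ for at least $\delta T$ integers $h$. Every level larger than $2N$ has the latter property, so $T_0\lesssim N$. Since $\delta T_0\ge2$, one of these integers is nonzero, and therefore $r(\Lambda)\le T_0$.

We show by induction that
\begin{equation}\label{eq:lower}
\nu(0,T)\ge\beta\log(T/T_*)\qquad\text{for all levels }T<T_0\text{ with }T\le N/C_1 .
\end{equation}
This is trivial for $T\le T_*$. For larger $T$ it suffices to find a level $t<T$ with $\nu(t,T)\ge\beta\log(T/t)$, and there are three cases.
\begin{itemize}
\item If $T$ is irregular, take $t=T/2$ and use \eqref{eq:irregular}.
\item If $T$ is regular and $[T/K^2,T/K]$ contains a regular level $t$, apply Proposition~\ref{prop:dichotomy}. Alternative (b) is excluded by the minimality of $T_0$, and (a) gives the required bound by the choice of $K$.
\item If all levels in $[T/K^2,T/K]$ are irregular, take $t=T/K^2$. By \eqref{eq:irregular}, $\nu(t,T)\ge\log_2K\ge\beta\log K^2$.
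\end{itemize}
This proves \eqref{eq:lower}. Since $T_0\lesssim N$, it follows that $\nu(0,T_0)\ge\beta\log T_0-O(1)$. Adding the estimate of Proposition~\ref{prop:upper}, we conclude that
\[
\|f\|_1=\nu(0,T_0)+\nu(T_0,\infty)\ge\frac4{\pi^2}\log N+\Big(\beta-\frac4{\pi^2}\Big)\log T_0-O(1).
\]
As $T_0\ge r(\Lambda)\ge1$, the theorem follows. \qed

\end{document}
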